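\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{A Peeling Approach to Griggs's Conjecture\\ on Chain Partitions of the Boolean Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study which lists of sizes occur in partitions of the Boolean lattice $B_n$ into chains. Griggs conjectured in 1988 that a list occurs exactly when it is dominated by the list of sizes in a symmetric chain decomposition. We prove this conjecture for all sufficiently large $n$. More strongly, we show that the set of levels met by each chain can be prescribed arbitrarily, provided that every level is requested the right number of times. The proof starts from a fractional solution and peels off one level at a time while keeping the remainder feasible. We also give a small poset showing that a fractional solution alone is not enough.
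\end{abstract}

\section{Introduction}

Partitioning the Boolean lattice $B_n=2^{[n]}$ into chains is one of the oldest themes of extremal set theory. Let $L_k$ be the \emph{level} of all $k$-element sets, and let $N_k=\binom nk$. The \emph{type} of a chain is the set of sizes of its members. The starting point of the subject is the symmetric chain decomposition.

\begin{theorem}[de Bruijn, Tengbergen and Kruyswijk \cite{BTK}]\label{thm:scd}
The lattice $B_n$ can be partitioned into chains whose types have the form $\{i,i+1,\dots,n-i\}$.
\end{theorem}

Let $\lambda_1\ge\lambda_2\ge\cdots$ be the sizes of these chains, padded with zeros. Any $j$ chains contain at most $\sum_k\min\{j,N_k\}=\lambda_1+\dots+\lambda_j$ sets. Hence the sizes $\mu_1\ge\mu_2\ge\cdots$ in any chain partition are \emph{dominated} by $\lambda$, that is, $\mu_1+\dots+\mu_j\le\lambda_1+\dots+\lambda_j$ for all $j$. Griggs proposed that this is the only obstruction.

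\begin{conjecture}[Griggs \cite{Gri}]\label{conj}
For every integer partition $\mu$ of $2^n$ dominated by $\lambda$, the lattice $B_n$ can be partitioned into chains of sizes $\mu_1,\mu_2,\dots$.
\end{conjecture}

Earlier work has concentrated on chains of nearly equal size. Lonc \cite{Lon} proved that, for fixed $h$ and large $n$, all chains but one can have size $h$, and Tomon \cite{Tom16} allowed $h$ to grow with $n$. The case of $N_{\lfloor n/2\rfloor}$ chains whose sizes differ by at most one is a conjecture of F\"uredi \cite{Fur}. Following bounds in \cite{HLST,Tom15,Tom16}, Sudakov, Tomon and Wagner \cite{STW} proved an approximate version of this case: all but an $n^{-1/8+o(1)}$ fraction of the chains can have size within a factor $1+O(n^{-1/16})$ of the average. Their theorem is the closest published result to ours.

We treat Conjecture~\ref{conj} through a finer question, in which the types are prescribed.

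\begin{problem}\label{prob}
Given nonempty sets $T_c\subseteq\{0,1,\dots,n\}$ $(c\in I)$ such that each $k$ lies in exactly $N_k$ of them, find a partition of $B_n$ into chains of types $T_c$ $(c\in I)$.
\end{problem}

\begin{theorem}\label{thm:main}
There is $n_0$ such that every instance of Problem~\ref{prob} with $n\ge n_0$ has a solution.
\end{theorem}

The partition $\lambda$ is conjugate to the list of level sizes. Thus, by the Gale--Ryser theorem \cite{Gal,Rys}, if $\mu$ is dominated by $\lambda$, there is a $(0,1)$-matrix with row sums $\mu_c$ and column sums $N_0,\dots,N_n$. Its rows form an instance of Problem~\ref{prob}, and we obtain the following.

\begin{corollary}
Conjecture~\ref{conj} holds for all $n\ge n_0$.
\end{corollary}

The same deduction works for any union of levels, since the other levels can be filled with one-element chains. In particular, it proves the version for the upper half of $B_n$ posed in \cite[Conjecture~4.2]{STW}, for $n\ge n_0$. We do not compute $n_0$, and we do not settle Conjecture~\ref{conj} for small $n$.

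Our strategy comes from the work of Takazawa and Yokoi \cite{TY} on common independent sets of two matroids. They round a uniform fractional vector to one class of the partition, under the additional requirement that the remainder stay feasible, and then iterate. Baranyai's factorization of complete hypergraphs \cite{Bar} is an earlier argument of this kind, and Arndt et al.\ \cite{AMPSZ} gave a randomized version for matroids. In Problem~\ref{prob}, the uniform solution gives each $c$ a uniformly random maximal chain, and the object to be peeled off is a perfect matching between $L_k$ and $\{c\mid k\in T_c\}$. In \cite{TY} the requirement on the remainder defines generalized polymatroids and is therefore met exactly. Here we meet it approximately and repair the error before the next step. The main point is that a fractional solution can be repaired on one level \emph{without changing it on any later level}.

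Section~\ref{sec:pre} collects tools on flows and random choices. Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and Section~\ref{sec:ex} shows why integrality alone does not give such a proof.

\section{Preliminaries}\label{sec:pre}

\subsection{Boolean Lattice}

We write $x+i$ for $x\cup\{i\}$ and $x-i$ for $x\setminus\{i\}$. The \emph{depth} of an integer $k$, and of a set of size $k$, is $\min\{k,n-k\}$. A \emph{star} is the family of all sets covering a given set, or of all sets covered by it. The \emph{density} of a probability distribution is always taken with respect to the uniform distribution.

We choose small positive constants $\eta,\kappa,\delta$ and a large integer $s$, in this order, each depending on the earlier ones. Then $n$ is taken large. Implicit constants may depend on these choices unless stated otherwise. Put $K=\lfloor\kappa n\rfloor$ and $R=30$. An integer or a set is \emph{inner} if its depth exceeds $K$.

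\begin{lemma}\label{lem:couple}
Let $i\le n/10$, and let $\gamma\ge0$ be at most a small absolute constant. Let $d\colon L_i\cup L_{n-i}\to\{0\}\cup[1-\gamma,1+\gamma]$. Suppose that, for each set in either level, $d$ vanishes on at most a $\gamma$-fraction of the sets comparable with it in the other level. Then there is a distribution on comparable pairs $(x,t)\in L_i\times L_{n-i}$ whose two marginals are proportional to $d$. Its density is $0$ if $d(x)d(t)=0$ and is $1+O(\gamma)$ otherwise, with an absolute implicit constant.
\end{lemma}
\begin{proof}
The case $i=0$ is trivial. Otherwise the inclusion graph is the bipartite double of a Kneser graph. It is regular of some degree $\Delta$, with second eigenvalue $\Delta i/(n-i)\le\Delta/9$ \cite{Lov}. Hence at least $4\Delta|Y|/9$ edges leave any vertex set $Y$ with $|Y|\le N_i$. In the subgraph $\Gamma$ induced on the support of $d$, at least $\Delta|Y|/3$ edges leave any such set.

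Rescale $d$ to have mean $1$ on each level; it is still $1+O(\gamma)$ on its support. The numbers $b(v)=\Delta d(v)-\deg_\Gamma(v)=O(\gamma\Delta)$ have the same sum on both sides of $\Gamma$. Regard them as supplies in $L_i$ and demands in $L_{n-i}$. By the max-flow min-cut theorem, they are met by a signed flow $g$ in $\Gamma$ with $|g|=O(\gamma)$. The density $1+g(x,t)$ on the edges of $\Gamma$ is as required.
\end{proof}

\subsection{Flows within a Level}

Let $k$ be inner. The \emph{Johnson graph} on $L_k$ joins $z$ and $z'$ if $|z\cap z'|=k-1$. It is $k(n-k)$-regular, and permutations of $[n]$ act transitively on its edges. Let $S$ be the transition matrix of its simple random walk. A \emph{flow} is an antisymmetric function $F$ on adjacent pairs, and its \emph{divergence} is $z\mapsto\sum_{z'}F(z,z')$. For a function $\xi$ on $L_k$ with sum zero, define the norm
\[
\|\xi\|=\min\{\,n^2\max|F| \mid F\text{ is a flow with divergence }\xi\,\}.
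\]

\begin{lemma}\label{lem:norm}
All entries of $S^R$ are $O(n^{-R})$. If $\xi$ has sum zero, then
\[
\|\xi\|=O(n\|\xi\|_\infty)\quad\text{and}\quad\|\xi\|=O(\|\xi\|_\infty+n\|S^R\xi\|_\infty).
\]
The implicit constants depend only on $\kappa$.
\end{lemma}
\begin{proof}
A walk of length $R$ from $y$ to $z$ makes $2R$ coordinate changes, and any coordinate outside $y\triangle z$ that it changes is changed at least twice. So there are $O(n^R)$ such walks, each of probability $O(n^{-2R})$.

Next, send $\xi(z)/N_k$ from each $z$ to each $z'$ along a uniformly random shortest path. By edge-transitivity, each edge carries at most $2n\|\xi\|_\infty/(k(n-k))$ in expectation. This gives the first bound. For the second, write $\xi=S^R\xi+\sum_{j<R}(S^j\xi-S^{j+1}\xi)$, and note that $\zeta-S\zeta$ is the divergence of the flow $(\zeta(z)-\zeta(z'))/(k(n-k))$.
\end{proof}

A \emph{cluster} at level $k$ is a nonempty family of at most nine sets of $L_k\cup L_{k+1}$ with at least $k-3$ common elements. Let $A\subseteq L_{k-1}$ and $Z\subseteq L_k$. A common element $i$ is a \emph{witness} if $y-i\in A\cup Z$ for every member $y$ of the cluster. The pair $(A,Z)$ is \emph{$\beta$-thick} if every cluster has at least $\beta n$ witnesses. The next lemma is a path comparison in the manner of \cite{DS}.

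\begin{lemma}\label{lem:route}
Let $(A,Z)$ be $\beta$-thick, and let $\xi$ have sum zero and vanish outside $Z$. Then $\xi$ is the divergence of a flow $F'$ that uses only edges $zz'$ with $z,z'\in Z$ and $z\cap z'\in A$, and satisfies $|F'|=O(\|\xi\|/n^2)$. The implicit constant depends only on $\beta$.
\end{lemma}
\begin{proof}
Call the permitted edges \emph{good}. Let $\psi_y$ be the point mass at $y$ if $y\in Z$, and the uniform distribution on the neighbors of $y$ in $Z$ otherwise. The clusters $\{y+j\}$ show that $y$ has at least $(\beta n-1)(n-k)$ such neighbors. Thus $\psi_y$ is at most a constant times the law of one step of the lazy random walk from $y$.

For distinct $z,z'\in L_k$ at distance $d\le3$, choose uniformly a shortest path $z=z_0,\dots,z_d=z'$, an element $j\notin z\cup z'$, and an element $i\in z\cap z'$. Consider the walk
\[
z,\quad z_0-i+j,\quad z_1-i+j,\quad\dots,\quad z_d-i+j,\quad z'.
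\]
If $z,z'\in Z$, all its edges are good whenever $i$ is a witness for the cluster consisting of $z$, $z'$, the sets $(z_r\cap z_{r+1})+j$, and the sets $z_r+j$. This has probability at least $\beta$.

Let $F$ attain $\|\xi\|$. For each edge with $F(y,y')>0$, draw $z$ from $\psi_y$ and $z'$ from $\psi_{y'}$. Send $F(y,y')$ along the above walk conditioned on being good, or send nothing if $z=z'$. The expected flow $F'$ has divergence $\sum_y\xi(y)\psi_y=\xi$.

Up to a constant factor, the law of our walk is bounded by that of the unconditioned walk whose ends are lazy steps from $y$ and $y'$. The latter rule commutes with permutations of $[n]$ and uses at most five edges. Summed over all ordered adjacent pairs $(y,y')$, it therefore uses each edge at most ten times in expectation. Hence $|F'|=O(\max|F|)$.
\end{proof}

\subsection{Random Choices}

We use the local lemma \cite{EL} together with the bound on conditional probabilities from \cite{HSS}. The form below is obtained by giving an event $B$ the weight $e^{\varepsilon|V(B)|}\Pr(B)$ in the general statement. Here $V(B)$ is a nonempty set of variables that determines $B$.

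\begin{theorem}[\cite{EL,HSS}]\label{thm:lll}
Consider finitely many independent variables and finitely many bad events. Let $\varepsilon>0$, and suppose that every variable $v$ satisfies
\[
\sum_{B\text{ bad},\ v\in V(B)}e^{\varepsilon|V(B)|}\Pr(B)\le1-e^{-\varepsilon}.
\]
Then with positive probability no bad event occurs. Conditioned on this, every event $E$ has probability at most $e^{\varepsilon|V(E)|}\Pr(E)$.
\end{theorem}

\begin{lemma}\label{lem:select}
Consider independent variables and the following two families.
\begin{itemize}
\item[\rm(i)] Bad events of probability $\exp(-n^{\Omega(1)})$, where each event depends on $n^{O(1)}$ variables and each variable affects $n^{O(1)}$ events.
\item[\rm(ii)] A family of $2^{O(n)}$ sums $\sum_cY_c$ of at most $2^n$ terms each, where $0\le Y_c\le b_c=O(n^{-R})$ and $\sum_cb_c=O(n)$. Within a sum, each term depends on $O(n^2)$ variables and each variable affects $O(n^2)$ terms.
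\end{itemize}
Then some outcome avoids all bad events and keeps every sum within $n^{-4}$ of its mean.
\end{lemma}
\begin{proof}
Terms with $b_c\le4^{-n}$ contribute at most $2^{-n}$ to a sum. Divide the others into at most $2n$ groups of the form $b/2<b_c\le b$. A group has $O(n/b)$ terms and depends on $O(n^3/b)$ variables, each of which changes its total by $O(n^2b)$. By the bounded differences inequality \cite{McD}, the total deviates from its mean by more than $n^{-6}$ with probability at most $2\exp(-\Omega(n^{-19}/b))$. Declare this event bad as well.

Take $\varepsilon=n^{-D}$ with $D$ a large constant. Since $1/b=\Omega(n^{30})$, each new event has $e^{\varepsilon|V(B)|}\Pr(B)\le\exp(-n^{10})$. The events in (i) have $\varepsilon|V(B)|\le1$. Thus Theorem~\ref{thm:lll} applies.
\end{proof}

In a \emph{proposal experiment}, each member $c$ of a finite set independently proposes to at most one target, choosing $z$ with probability $p(c,z)=O(1/n)$. We assume that $p(z):=\sum_cp(c,z)=O(1)$. A target with exactly one proposer is matched to it, which defines a matching $M$. For a bounded number of disjoint pairs $c_jz_j$, independence gives
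\begin{equation}\label{eq:poisson}
\Pr(c_jz_j\in M\text{ for all }j)=(1+O(1/n))\prod_jp(c_j,z_j)\,e^{-p(z_j)}.
\end{equation}
A function $\Phi$ of a matching is \emph{stable} if proposers and targets can be given weights $0\le a(v)=O(1/n)$, of total $O(1)$, with the following property: $|\Phi(M)-\Phi(M')|$ is at most the weight of the vertices covered by $M\triangle M'$.

\begin{lemma}\label{lem:stable}
If $\Phi$ is stable, then $\Pr(|\Phi(M)-\E\Phi(M)|>n^{-1/4})\le\exp(-\Omega(\sqrt n))$.
\end{lemma}
\begin{proof}
Fix an outcome. Let $V$ be the sum over $c$ of the expected squared change of $\Phi$ when the choice of $c$ is resampled. If $V\le v$ for all outcomes, then $\Pr(|\Phi-\E\Phi|>t)\le2e^{-t^2/(4v)}$ \cite{BLM}. So it suffices to show $V=O(1/n)$.

Let $h(z)$ be the weight of $z$ and its proposers if there are at most two of them, and $0$ otherwise. Then $h=O(1/n)$ and $\sum_zh(z)=O(1)$. Withdrawing a proposal from $z$ changes $\Phi$ by at most $h(z)$. If $c$ then proposes to a different target $z'$, the further change is at most $a(c)+h(z')$. Hence
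\[
V\le4\sum_zh(z)^2+2\sum_{c,z'}p(c,z')(a(c)+h(z'))^2=O(1/n).\qedhere
\]
\end{proof}

\section{Peeling Approach}\label{sec:main}

Fix an instance of Problem~\ref{prob}. Section~\ref{sec:gen} describes the fractional solutions that we maintain. Section~\ref{sec:outer} disposes of the outermost levels, and Section~\ref{sec:init} constructs a fractional solution for the rest. Section~\ref{sec:round} gives the rounding tools, and Section~\ref{sec:ind} carries out the induction.

\subsection{General Method}\label{sec:gen}

We call the indices $c\in I$ \emph{rows}; there are at most $2^n$ of them. The \emph{depth} of $c$ is the least depth of a member of $T_c$, so at most $2N_i$ rows have depth $i$. A row is \emph{special} if its depth is at most $K$, and \emph{ordinary} otherwise. We first choose the chains of the special rows. The inner sets used by these chains are called \emph{holes}. For inner $m$, let $Z_m$ be the family of non-holes in $L_m$, and let $I_m$ be the set of ordinary rows with $m\in T_c$. Then $|I_m|=|Z_m|$.

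Every ordinary row will climb from $\emptyset$ one level at a time, also through the levels outside its type. It suffices to arrange that, for each inner $m$, the rows of $I_m$ pass through distinct members of $Z_m$.

Each ordinary row will be given a set $\widehat T_c\supseteq T_c$. A set is \emph{admissible} for $c$ unless it is a hole whose size lies in $\widehat T_c$. A \emph{plan} for a row at \emph{position} $x_c\in L_{k-1}$ is the law of a random chain
\[
x_c=X_{k-1}\subset X_k\subset\dots\subset X_{n-K},\qquad X_l\in L_l .
\]
A \emph{transition into level $l$} is the conditional law of $X_l$ given values of all earlier terms. It is \emph{$C$-regular} if it gives probability in $[1/(Cn),C/n]$ to every admissible set covering $X_{l-1}$, and probability $0$ to all other sets. For inner $m$, $l\in\{m-1,m\}$ and $y\in L_l$, define the \emph{load}
\[
\ell_{m,l}(y)=\sum_{c\in I_m}\Pr\nolimits_c(X_l=y).
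\]
The plans form a fractional solution if $\ell_{m,m}=\one_{Z_m}$ for every remaining $m$. The following lemma lets us restore this equation on the next level without affecting later ones.

\begin{lemma}\label{lem:swap}
Let $k$ be inner, and consider a plan at a position in $L_{k-1}$. Suppose that the law $w$ of $X_k$ has support $O\subseteq Z_k$ and nonzero values in $[1/(Cn),C/n]$, and that the transitions into level $k+1$ are $C$-regular. Suppose also that, for each $z\in O$, the union $z\cup z'$ is a hole for at most $|O|/5$ sets $z'\in O$.

Let $w'$ be a distribution with $|w'-w|\le\gamma w$, where $\gamma$ is small in terms of $C$. Then there is a plan in which $X_k$ has law $w'$ and $(X_{k+1},\dots,X_{n-K})$ has the same law as before. Its transition probabilities into level $k+1$ change by factors $1+O(\gamma)$, with a constant depending only on $C$. Its later transitions are mixtures of old transitions from the same set.
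\end{lemma}
\begin{proof}
Join distinct $z,z'\in O$ if $z\cup z'$ is not a hole. We have $|O|\ge n/C$, and any two vertices have at least $|O|/2$ common neighbors. For every ordered pair $(z,z')$, send $(w'(z')-w(z'))/|O|$ from $z$ to $z'$, divided equally among the paths of length two. The resulting flow $g$ has net inflow $w'-w$, and $|g|=O(\gamma/n^2)$.

Sample the old plan. For each edge with $g(z,z')>0$, the event $(X_k,X_{k+1})=(z,z\cup z')$ has some probability $q\ge(Cn)^{-2}$. On this event, replace $X_k$ by $z'$ with probability $g(z,z')/q$. The events are disjoint, so $X_k$ acquires the law $w'$, and no later term changes. The probability of each value of $(X_k,X_{k+1})$ changes by a factor $1+O(\gamma)$. The replacement depends only on $(X_k,X_{k+1})$ and an independent coin, which gives the last assertion.
\end{proof}

We call this operation \emph{rerouting to $w'$}.

\subsection{Rows Meeting the Outermost Levels}\label{sec:outer}

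\begin{proposition}\label{prop:outer}
The special rows have pairwise disjoint chains of the prescribed types with the following properties.
\begin{itemize}
\item[\rm(H1)] For every $z\in B_n$, a uniformly random maximal chain through $z$ contains at most $\eta$ holes other than $z$ in expectation.
\item[\rm(H2)] For $K<i\le2K$ and comparable $x\in L_i$, $t\in L_{n-i}$, a uniformly random maximal chain of the interval $[x,t]$ has a hole strictly between its ends with probability at most $1/2$.
\item[\rm(H3)] Every Hamming ball of radius $100$ contains $O(1)$ holes of depth greater than $2K$.
\end{itemize}
\end{proposition}
\begin{proof}
We treat the rows of depth $i$ in stage $i$, for $i=0,\dots,K$. Each receives a \emph{path}, meaning a saturated chain from $L_i$ to $L_{n-i}$, and uses the members whose sizes lie in its type. The \emph{interior} of a path omits its two ends. Let $W$ be the union of the interiors from earlier stages. We halt unless the following hold.
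\begin{itemize}
\item[(a)] For all comparable $x\in L_i$ and $t\in L_{n-i}$, the interior of a uniformly random path from $x$ to $t$ meets $W$ with probability at most $1/2$.
\item[(b)] For each set of depth $i$, at most an $\eta$-fraction of the sets comparable with it in the opposite level lie in $W$.
\end{itemize}

\emph{Choice of the ends.} Apply Lemma~\ref{lem:couple}, using (b), to the indicator of the unused sets of depth $i$. After scaling, we obtain a fractional matching between the unused sets of $L_i$ and those of $L_{n-i}$ that covers the smaller side. Hence there is such an integral matching. Give distinct edges of it to the rows of depth $i$ whose types contain both $i$ and $n-i$. Distribute the remaining unused sets of depth $i$ among the other rows of depth $i$ according to their types; the numbers agree. Each of these rows obtains its second end, which it does not use, from a fixed perfect matching of the inclusion graph between $L_i$ and $L_{n-i}$. Thus every set is an end for at most two rows.

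\emph{Choice of the paths.} Let each row independently pick a uniformly random path between its ends, conditioned on its interior avoiding $W$. By (a), the expected number of these paths through a set of depth $i+r$, $r\ge1$, is at most
\begin{equation}\label{eq:outer}
4\,\frac{\binom{i+r}{r}}{\binom{n-2i}{r}}=4\prod_{j=1}^r\frac{i+j}{n-2i-j+1}\le16\kappa\,2^{-r}.
\end{equation}
Indeed, the factors increase with $j$, and the first lies in $[1/n,2\kappa]$. For $i+r=\lfloor n/2\rfloor$ the product is at most $2^{-0.9n}$, as $\kappa$ is small. So the factors with $2\le j\le r$ always have geometric mean at most $1/2$.

Declare it bad that two given interiors contain a given set. For a star $Y$ of inner depth $i+r$, put $u=16\kappa2^{-r}|Y|$ and $q=\lceil12u+\sqrt n\,\rceil$, and declare it bad that $q$ given paths all meet $Y$. A path meets at most $n^2$ such stars. With $\varepsilon=\ln2$, the sum in Theorem~\ref{thm:lll} is therefore at most
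\[
128\kappa+n^2\max_Y\frac{2^qu^{q-1}}{(q-1)!}\le128\kappa+4n^22^{-\sqrt n}<\frac12 .
\]
We draw the paths conditioned on no bad event occurring. All sets used so far are then distinct.

\emph{A tail bound.} Fix a collection of stages and a weight function $\varphi\ge0$ on $B_n$ under which every chain has weight at most $b$. Let $\varphi^*$ be the total weight of the interiors drawn in these stages before any halt. Let $a$ be at least the sum of $16\kappa2^{-r}\varphi(z)$ over these stages $i$ and all sets $z$ of depth $i+r>i$.

By Theorem~\ref{thm:lll}, nonnegative functions $h_c$ of the individual paths of one stage satisfy $\E\prod_c(1+h_c)\le\prod_c(1+2\E_0h_c)$. Here $\E_0$ refers to the independent choices, and the inequality follows by expanding the product. Applying this in successive stages gives $\E e^{\nu\varphi^*/b}\le\exp(2(e^\nu-1)a/b)$ for $\nu\ge0$. Hence
\[
\Pr(\varphi^*\ge\tau)\le(2ea/\tau)^{\tau/b}\qquad(\tau\ge2a).
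\]
We use this in five ways.
\begin{enumerate}
\item For $i\le2K$ and comparable $x\in L_i$, $t\in L_{n-i}$, let $\varphi(y)$ be the probability that $y$ is interior to a uniform path from $x$ to $t$. Take the stages before $i$, with $a=32\kappa$, $b=4/n$ and $\tau=1/2$.
\item For a set of depth $i$, $1\le i\le K$, let $\varphi$ be the uniform distribution on the comparable sets of the opposite level. Take the stages before $i$, with $a=16\kappa$, $b=1/(n-1)$ and $\tau=\eta$.
\item For $z\in B_n$, let $\varphi(y)$ be the probability that $y$ lies on a uniform maximal chain through $z$, restricted to inner $y$ at least two levels from $z$. Take all stages, with $a=64\kappa$, $b=O(n^{-2})$ and $\tau=\eta/2$.
\item Let $\varphi$ be the indicator of a star in an inner level. Take the stages up to $K-n^{1/4}$, with $a=n2^{-n^{1/4}}$, $b=1$ and $\tau=n^{0.8}$.
\item Let $\varphi$ be the indicator of the sets of depth greater than $2K$ in a ball of radius $100$. Take all stages, with $a=n^{101}2^{-K}$, $b=201$ and $\tau$ a large constant.
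\end{enumerate}
As $\kappa$ is small in terms of $\eta$, each of these $O(3^n)$ events has probability at most $8^{-n}$. Fix an outcome in which none occurs.

By 1 and 2, the process never halts and (H2) holds. By 5, (H3) holds. The bad events of the last $n^{1/4}$ stages, together with 4, show that a star $Y$ in an inner level contains at most $192\kappa|Y|+o(n)\le\eta|Y|/4$ holes. Combined with 3, this gives (H1).
\end{proof}

By counting, these chains cover every set of depth at most $K$. We fix them from now on.

\subsection{Initial Fractional Solution}\label{sec:init}

\begin{proposition}\label{prop:init}
Put $\Lambda=11/\kappa$. The ordinary rows have sets $\widehat T_c$ and plans at $\emptyset$ in which all transitions are $\Lambda$-regular, and whose loads $\ell^0$ satisfy the following for every inner $m$.
\begin{itemize}
\item[\rm(P1)] $\ell^0_{m,m}\le5$ and $\ell^0_{m,m-1}\le5/\kappa$, and $\ell^0_{m,m-1}\ge\kappa/3$ on non-holes.
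\item[\rm(P2)] $\|\ell^0_{m,m}-\one_{Z_m}\|=o(1)$.
\end{itemize}
\end{proposition}
\begin{proof}
We construct distributions on maximal chains and truncate them at level $n-K$. Call a hole \emph{shallow} if its depth is at most $2K$, and \emph{deep} otherwise. We have $N_{i-1}/N_i\le4\kappa$ for $i\le3K$. There are at most $3N_K$ special rows, so deep holes form an $e^{-\Omega(n)}$ fraction of each level. We ignore them at first.

Treat the depths $i=K+1,\dots,3K$ in order. On $L_i\cup L_{n-i}$, let $d(z)=0$ if $z$ is a shallow hole. Otherwise let $d(z)$ be $1$ minus the contribution to $\ell_{|z|,|z|}(z)$ of the rows already treated. Their densities will be at most $4$, so this contribution is at most $8\sum_{r\ge1}(4\kappa)^r\le\eta$. By (H1), Lemma~\ref{lem:couple} applies to $d$. Each row of depth $i$ draws $(x,t)$ from the resulting distribution. It then draws a uniform maximal chain through $x$ and $t$, conditioned on avoiding shallow holes with sizes in $T_c$. By (H2), the nonzero values of its density lie in $[1/2,4]$. Rows of depth greater than $3K$ draw uniform maximal chains.

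We can ensure that the densities at depth $i\le3K$ differ from $1$ by at most $3\cdot2^{2K-i}$. This is clear for $i\le2K$. For larger $i$, induction shows that $d$ differs from a constant on each level by at most
\[
\sum_{r\ge1}2(4\kappa)^r\cdot3\cdot2^{2K-i+r}\le50\kappa\,2^{2K-i}.
\]
After rescaling $d$, we may therefore use Lemma~\ref{lem:couple} with $\gamma=100\kappa\,2^{2K-i}$, which proves the claim since $\kappa$ is small.

Now $\ell_{m,m}=\one_{Z_m}$ if $m$ has depth at most $2K$. For all other $m$ we have $\ell_{m,m}=1\pm e^{-\Omega(n)}$. Up to depth $3K$ the error comes only from the number of deep holes. Beyond depth $3K$ it also includes at most $\sum_{i\le3K}2(4\kappa)^{3K-i}\cdot3\cdot2^{2K-i}=O(2^{-K})$.

Finally, condition each distribution on avoiding deep holes with sizes in $T_c$, an event of probability $1-e^{-\Omega(n)}$. Put $\widehat T_c=T_c\cup\{i,n-i\}$ if $c$ has depth $i\le2K$, and $\widehat T_c=T_c$ otherwise. The density now lies in $[1/2,5]$ on chains of admissible sets and is $0$ on other chains. By (H1), its average over the continuations of an admissible initial segment lies in $[(1-\eta)/2,5]$. So each admissible step from $x$ has probability within a factor $11$ of $1/(n-|x|)$, which gives $\Lambda$-regularity. The same bounds give (P1), because $(1-\eta)N_m\le|I_m|\le N_m$ and $\kappa\le N_m/N_{m-1}\le1/\kappa$.

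For (P2), let $\xi=\ell^0_{m,m}-\one_{Z_m}$. Then $|\xi(z)|\le4p(z)+e^{-\Omega(n)}$, where $p(z)$ is the expected number of deep holes other than $z$ on a uniform maximal chain through $z$. By (H3), a level at distance $r$ contributes $O(n^{-\min\{r,4\}})$ to $p(z)$; for $r>4$, condition on the set four levels before it. Hence $\|\xi\|_\infty=O(1/n)$, and the levels with $r>4$ contribute $O(n^{-3})$ in total. A single hole with $r\le4$ contributes $O(1)$ to $\sum_zp(z)$, and by (H3) only $O(1)$ such holes affect a given value of $S^Rp$. Thus $\|S^R\xi\|_\infty=O(n^{-3})$, and Lemma~\ref{lem:norm} gives (P2).
\end{proof}

\subsection{Rounding a Fractional Perfect Matching}\label{sec:round}

Let $k$ be inner. A \emph{configuration} $(U,Z,w)$ with constants $C,\beta$ consists of rows $U\subseteq I_k$ at positions $x_c\in L_{k-1}$, a family $Z\subseteq Z_k$ with $|Z|=|U|$, and distributions $w_c$ $(c\in U)$. We require that $w_c$ has support $O_c=\{z\in Z\mid z\supset x_c\}$ and nonzero values in $[1/(Cn),C/n]$, and that $(\{x_c\mid c\in U\},Z)$ is $\beta$-thick. The configuration is \emph{balanced} if $\sum_cw_c=\one_Z$.

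\begin{lemma}\label{lem:balance}
Let $\xi$ have sum zero and vanish outside $Z$. Then $\xi=\sum_{c\in U}t_c$, where each $t_c$ has sum zero and $|t_c|\le O(\|\xi\|)\,w_c$. The implicit constant depends only on $C$ and $\beta$.
\end{lemma}
\begin{proof}
Take $F'$ from Lemma~\ref{lem:route}. For one row $c$ at each occupied position, put $t_c(z)=\sum_{z'\in O_c\setminus\{z\}}F'(z,z')$ for $z\in O_c$. All other values are $0$.
\end{proof}

A balanced configuration contains a perfect matching, by the integrality of the bipartite matching polytope. We need one that nearly preserves exponentially many linear functions. Chekuri, Vondr\'ak and Zenklusen \cite{CVZ} achieve this in general graphs by giving up a small fraction of the edges. We use expansion to avoid any loss; the averaging argument is related to the method of exchangeable pairs \cite{Cha}. For a function $f$ on the support of $w$, write $f(w)=\sum_{c,z}w_c(z)f(c,z)$ and $f(M)=\sum_{cz\in M}f(c,z)$.

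\begin{lemma}\label{lem:round}
Let $(U,Z,w)$ be balanced, and let $\mathcal F$ be a family of $2^{O(n)}$ functions with $0\le f=O(n^{-R})$ and $f(w)=O(1)$. Then the support of $w$ contains a perfect matching $M$ with $|f(M)-f(w)|\le n^{-4}$ for all $f\in\mathcal F$.
\end{lemma}
\begin{proof}
Put $N=|Z|$. For $Y\subseteq Z$ with $|Y|\le N/2$, apply Lemmas~\ref{lem:norm} and~\ref{lem:balance} to $\one_Y-(|Y|/N)\one_Z$. Since $t_c(Y)=-t_c(Z\setminus Y)$, we get
\[
|Y|/2\le\sum_ct_c(Y)\le O(n)\sum_cw_c(Y)\,w_c(Z\setminus Y).
\]
Thus the symmetric stochastic matrix $w^\top w$ has conductance $\Omega(1/n)$. Its spectral gap is at least half the square of the conductance \cite{SJ}, so the second singular value of $w$ is at most $1-n^{-3}$.

Put $\nu=n^7$ and $h=n^5$. Choose a perfect matching $M$ in the support of $w$ that minimizes $\Phi(M)=\sum_f\cosh(\nu D_f)$, where $D_f=f(M)-f(w)$. Let $c(z)$ be the partner of $z$, and put $Q(z,z')=w_{c(z)}(z')$. This doubly stochastic matrix has the same singular values as $w$. Hence every entry of $Q^{h-1}$ is $(1+O(2^{-n}))/N$.

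Give each closed walk $z_0,\dots,z_h=z_0$ the weight $(N/h)\prod_jQ(z_j,z_{j+1})$, and decompose it into directed cycles, allowing loops. We obtain weights $\alpha_\sigma\ge0$ on cycles $\sigma$ of length at most $h$ such that
\[
\sum_{\sigma\ni(z,z')}\alpha_\sigma=N\,Q(z,z')\,Q^{h-1}(z',z)=(1+O(2^{-n}))\,Q(z,z').
\]
Reassigning $c(z)$ to $z'$ for every arc $(z,z')$ of $\sigma$ gives a perfect matching $M_\sigma$. For a given $f$, let $p_\sigma$ and $q_\sigma$ be the $f$-weights of the inserted and the removed edges. Then
\[
\sum_\sigma\alpha_\sigma p_\sigma=(1+O(2^{-n}))f(w),\qquad\sum_\sigma\alpha_\sigma q_\sigma=(1+O(2^{-n}))f(M),
\]
and $\nu p_\sigma,\nu q_\sigma=O(n^{-18})$. Using $e^u\le1+u+u^2$ for $|u|\le1$, we obtain
\[
0\le\frac1\nu\sum_\sigma\alpha_\sigma(\Phi(M_\sigma)-\Phi(M))\le\sum_f\Bigl(-D_f\sinh(\nu D_f)+O(n^{-18})(1+|D_f|)\cosh(\nu D_f)\Bigr).
\]
A summand is at most $-\frac12|D_f|\cosh(\nu D_f)$ if $|D_f|\ge1/\nu$, and at most $1$ otherwise. So $|D_f|\ge1/\nu$ implies $\cosh(\nu D_f)\le2\nu|\mathcal F|$. Therefore $|D_f|=O(n^{-6})$ for all $f$.
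\end{proof}

\subsection{Peeling Off One Level}\label{sec:ind}

Put $\beta=(\kappa/4)(\kappa e^{-6/\kappa}/32)^9$. Positions $x_c\in L_k$ and plans for all ordinary rows form a \emph{good state at level $k$} if the following hold.
\begin{itemize}
\item[(G1)] Transitions into level $k+1$ are $2\Lambda$-regular, and later transitions are $\Lambda$-regular.
\item[(G2)] $\|\ell_{m,l}-\ell^0_{m,l}\|_\infty\le kn^{-3}+\delta\max\{0,k+R+1-l\}$ for all loads with $l>k$.
\item[(G3)] $\|S^R(\ell_{m,m}-\ell^0_{m,m})\|_\infty\le kn^{-3}$ for all inner $m>k$.
\item[(G4)] If $k+1$ is inner, then $(\{x_c\mid c\in I_{k+1}\},Z_{k+1})$ is $\beta$-thick, and no position holds more than $n^{0.1}$ rows of $I_{k+1}$.
\item[(G5)] If $k$ is inner, then $c\mapsto x_c$ is a bijection from $I_k$ to $Z_k$.
\end{itemize}

\begin{proposition}\label{prop:step}
Let $1\le k<n-K$. From a good state at level $k-1$ we can obtain a good state at level $k$ in which the position of each row covers its previous position.
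\end{proposition}

Lemma~\ref{lem:round} does not control the loads on the next few levels. We therefore first place most rows by $s$ rounds of a random procedure, in the manner of the R\"odl nibble \cite{Rod}.

\begin{proof}
We monitor the numbers $\ell_{m,l}(y)$ with $l>k$ and $(S^R\ell_{m,m})(y)$ with $m>k$. Those of the first kind with $l\le k+R$ are called \emph{near}, and all others \emph{diffuse}. We must change each near quantity by at most $\delta$ and each diffuse quantity by at most $n^{-3}$. Rerouting changes none of them.

Each quantity is $O(1)$ and has the form $\sum_{c,z}\Pr_c(X_k=z)f(c,z)$, where $f(c,z)$ is the contribution of $c$ conditioned on $X_k=z$. All transitions beyond level $k$ will remain $2\Lambda$-regular. For a near quantity with $l=k+r$, this gives
\begin{equation}\label{eq:near}
f(c,z)\le r!\,(2\Lambda/n)^r,\qquad f(c,z)=0\text{ unless }z\subset y.
\end{equation}
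For a diffuse quantity we have $f=O(n^{-R})$, either by Lemma~\ref{lem:norm} or by the same estimate for the last $R$ steps.

A row with $k\notin T_c$ is called \emph{passive}. If $k\le K$, all rows are passive, and we perform only the first round of Step 2, with $U=Z=\emptyset$.

\medskip
\noindent\emph{Step 1: balancing.} Let $U=I_k$ and $Z=Z_k$, and let $w_c$ be the law of $X_k$. This is a configuration with constants $2\Lambda,\beta$. By (P2), (G2), (G3) and Lemma~\ref{lem:norm}, we have $\|\ell_{k,k}-\one_{Z_k}\|=O(\delta)$. By Lemma~\ref{lem:balance}, changing $w$ by factors $1+O(\delta)$ makes it balanced. Reroute the plans accordingly; the hypothesis on holes in Lemma~\ref{lem:swap} follows from (H1). All constants in this step depend only on $\kappa$. So we can choose $\delta\le\kappa/(20R)$ such that $w$ and the transitions into level $k+1$ change by factors in $[2/3,3/2]$.

\medskip
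\noindent\emph{Step 2: random rounds.} Put $\theta=e^{-1/2}/2>0.3$. After $j\le s$ rounds, the unplaced rows $U\subseteq I_k$ and the unused sets $Z\subseteq Z_k$ will form a balanced configuration, with $w_c$ the law of $X_k$ and with constants depending only on $\kappa$ and $j$. We will also have
\begin{equation}\label{eq:left}
|Y\cap Z|=(1-\theta)^j|Y\cap Z_k|+o(n)
\end{equation}
for every star $Y\subseteq L_k$, and for every family $Y=\{z'\in L_k\mid z'\supset x,\ z\cup z'\text{ is a hole}\}$ with $x\in L_{k-1}$ and $x\subset z\in Z_k$. By (H1), this guarantees the hypothesis on holes in Lemma~\ref{lem:swap}.

In a round, each $c\in U$ proposes to $z$ with probability $w_c(z)/2$ and is idle with probability $1/2$. Let $M$ be the resulting matching, and let $U',Z'$ be the unmatched parts of $U,Z$. By \eqref{eq:poisson}, up to factors $1+O(1/n)$,
\[
\Pr(cz\in M)=\theta w_c(z),\quad\Pr(c\in U')=\Pr(z\in Z')=1-\theta,\quad\Pr(c\in U',z\in Z')=(1-\theta)^2 .
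\]
Define a random distribution $w'_c$ as follows. If $cz\in M$, it is the point mass at $z$. If $c\in U'$ and $|w_c(Z')-(1-\theta)|\le2n^{-1/4}$, it is $w_c$ conditioned on $Z'$. In the remaining case, which has probability $\exp(-\Omega(\sqrt n))$ by Lemma~\ref{lem:stable}, it is $w_c$. Outside that case, $w'_c=(1+O(n^{-1/4}))w^*_c$, where
\[
w^*_c(z)=\one[cz\in M]+\frac{w_c(z)}{1-\theta}\,\one[c\in U',\,z\in Z'].
\]
It follows that $\bar w_c:=\E w'_c=(1+O(n^{-1/4}))w_c$.

\emph{Before} running the experiment, reroute each $c\in U$ to $\bar w_c$, and compute the functions $f$ from the rerouted plans. The proposals still use $w_c$. Afterwards, give $X_k$ the law $w'_c$ and keep the conditional laws given $X_k$. In the first round, each passive row also samples $X_k$ independently from its plan and conditions on the result. In this way every monitored quantity is preserved \emph{exactly} in expectation.

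We select the outcome by Lemma~\ref{lem:select}. It is a bad event for any of the following stable functions to deviate from its mean by more than $n^{-1/4}$.
\begin{itemize}
\item[(a)] The functions $w_c(Z')$ for $c\in U$, $\sum_{c\in U'}w_c(z)$ for $z\in Z$, and $|Y\cap Z'|/n$ for the families $Y$ in \eqref{eq:left}.
\item[(b)] For each near quantity, $\sum_{c\in U}\sum_zw_c^*(z)f(c,z)$. By \eqref{eq:near}, it is stable with weights $a(z)=3\max_cf(c,z)$ and $a(c)=2\sum_zw_c(z)f(c,z)$.
\item[(c)] For each cluster at level $k$, the number of surviving witnesses divided by $n$. Here we fix one row of $U$ at each occupied position, and a witness $i$ \emph{survives} if the rows and targets at the sets $y-i$ are all unmatched. Each row or target concerns at most nine witnesses, which gives stability. A witness survives if its rows are idle and its targets receive no proposal, so it survives with probability at least $2^{-9}e^{-9/2}-o(1)$.
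\item[(d)] In the first round, if $k+1$ is inner, one more function for each cluster at level $k+1$, described next.
\end{itemize}

For (d), regard the choices of the passive rows of $I_{k+1}$ as proposals to a second copy of $L_k$. Let $A$ be the family of sets in $L_k$ of which some copy is matched to a row of $I_{k+1}$. The function is $1/n$ times the number of witnesses for $(A,Z_{k+1})$, and it is stable as in (c).

To bound its mean, note that by (H1) at least $k-2-9\eta(k+2)\ge\kappa n/3$ common elements $i$ of the cluster make all the sets $y-i$ non-holes. By (P1) and (G2), before Step 1 every non-hole $z\in L_k$ had $\kappa/4\le\ell_{k+1,k}(z)\le6/\kappa$. So one copy of $z$ receives in expectation at least $\kappa/32$ proposals from $I_{k+1}$, and at most $6/\kappa$ proposals in all. Summing \eqref{eq:poisson} shows that each such $i$ is a witness with probability at least $(\kappa e^{-6/\kappa}/32)^9-o(1)$. Hence, if no bad event occurs, $(A,Z_{k+1})$ is $\beta$-thick.

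In the first round we add two further kinds of bad events. One is that the contribution of the passive rows to a near quantity deviates from its mean by more than $n^{-1/4}$. The other, when $k+1$ is inner, is that more than $n^{0.1}-1$ passive rows of $I_{k+1}$ choose a given set. Both have probability $\exp(-n^{\Omega(1)})$ by Chernoff's bound.

Every bad event depends only on rows of $I_m$, with $k\le m\le k+R+1$, whose positions lie in a Hamming ball of bounded radius. A position holds $n^{O(1)}$ such rows, since $\ell_{m,m}=O(1)$. Hence condition (i) of Lemma~\ref{lem:select} holds.

As the sums in (ii), take the contributions of the rows moving in this round to the diffuse quantities, and also the sums $\sum_{c\in U}\sum_zw'_c(z)S^R(y,z)$ for $y\in L_k$, for which we put $f(c,z)=S^R(y,z)$. The term of $c$ is at most $b_c=\max_zf(c,z)=O(n^{-R})$, where $z$ ranges over the possible values of $X_k$. Each of these values has probability $\Omega(1/n)$, so $\sum_cb_c=O(n)$. A row of $U$ shares possible targets with $O(n^2)$ rows of $U$, and the term of a passive row depends only on its own choice. So (ii) holds too.

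Fix the outcome given by Lemma~\ref{lem:select}. Diffuse quantities change by at most $n^{-4}$, and near quantities by $o(1)$. By (a) and (c), $(U',Z',w')$ is a configuration and satisfies \eqref{eq:left}.

It remains to balance it. The function $\xi=\sum_{c\in U}w'_c-\one_Z$ has sum zero, vanishes outside $Z'$, and satisfies $\|\xi\|_\infty=o(1)$ by (a). Its mean is $\bar\xi=\sum_ct_c$, where $t_c=\bar w_c-w_c$. Each $t_c$ is the divergence of the flow $(t_c(z)-t_c(z'))/|O_c|=O(n^{-9/4})$ on $O_c$. By (G4), at most $n^{0.1}$ of these flows use the same edge, so $\|\bar\xi\|=o(1)$. Moreover, $\|\xi-\bar\xi\|_\infty=o(1)$ and $\|S^R(\xi-\bar\xi)\|_\infty\le n^{-4}$. Lemma~\ref{lem:norm} now gives $\|\xi\|=o(1)$. By Lemmas~\ref{lem:balance} and~\ref{lem:swap}, we can balance the configuration and reroute, using factors $1+o(1)$. This completes the round.

\medskip
\noindent\emph{Step 3: the remaining rows.} Steps 1 and 2 together change the transitions into level $k+1$ by factors in $[1/2,2]$, and they keep later transitions $\Lambda$-regular. This justifies \eqref{eq:near} and gives (G1).

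After $s$ rounds, apply Lemma~\ref{lem:round} to the functions $f$ of the diffuse quantities. Place the remaining rows according to the resulting perfect matching, and condition their plans on it. This gives (G5), while (G4) was secured in the first round. In total, each diffuse quantity has changed by at most $(s+1)n^{-4}\le n^{-3}$.

Finally, consider a near quantity with $l=k+r$. By \eqref{eq:left} and averaging, at most $0.7^s\binom lr$ subsets of $y$ lie in $Z$. Each of them receives total weight $1$ from $U$, both before and after Step 3. By \eqref{eq:near}, Step 3 therefore changes the quantity by at most $0.7^s(2\Lambda)^R$. We choose $s$ so that this is at most $\delta/2$. The total change is then at most $\delta$, and (G2) and (G3) follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose the chains of the special rows by Proposition~\ref{prop:outer}. The plans of Proposition~\ref{prop:init} form a good state at level $0$. Apply Proposition~\ref{prop:step} for $k=1,\dots,n-K-1$. The positions of an ordinary row $c$ on the levels in $T_c$ form a chain of type $T_c$. By (G5), these chains partition the sets not used by the special rows.
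\end{proof}

\section{Example Incompatible with Exact Peeling}\label{sec:ex}

For the matroids treated in \cite{TY}, feasibility of the uniform vector already implies that a class can be peeled off. One might hope for an equally direct proof of Theorem~\ref{thm:main}, valid for all $n$ and using only the fact that a random maximal chain meets each level uniformly. The next example rules this out.

\begin{example}
Let $P$ be the disjoint union of two three-element chains, with levels $0,1,2$ of size two. Take the types $\{0,1\}$, $\{1,2\}$ and $\{0,2\}$. If each row chooses one of the two maximal chains uniformly, then every element has load $1$. However, each chain of a solution would have two elements and lie in one component of $P$. Both components have odd size, so there is no solution.
\end{example}

In this poset, two distinct elements of a level have no common lower or upper neighbor, so no weight can be moved between them. In $B_n$, such moves are supplied by Lemmas~\ref{lem:route} and~\ref{lem:swap}. It remains open whether Problem~\ref{prob} has a solution for every $n$.

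\end{document}
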